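\documentclass[11pt]{article}
\usepackage[a4paper,centering,vscale=0.75,hscale=0.7]{geometry}
\usepackage{mathrsfs,amssymb,amsmath,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\TV}{\mathrm{TV}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2 \rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{On smoothing and ergodicity for the three-dimensional
  Navier--Stokes equations with finite-dimensional L\'evy noise}
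\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We study the Navier--Stokes equations on the three-dimensional
  torus, forced on a finite set of Fourier modes that generates
  $\Z^3$. The noise is $W\circ T+\xi$, where $W$ is a Wiener process,
  $T$ is a subordinator and $\xi$ is any L\'evy process, all
  independent. We assume that the Laplace exponent of $T$ grows at
  least like a certain power of the logarithm, which covers Wiener
  noise and isotropic stable noise of every index. We prove that, at
  every viscosity, every Markov solution is strong Feller on $H^1$ and
  has at most one invariant measure, and that it is exponentially
  mixing in total variation if the noise has a moment of some positive
  order. Moreover, the laws of all Leray solutions, Markovian or not,
  are equivalent to one fixed measure at almost every time. Unique
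  ergodicity was previously known when all but finitely many modes are
  forced. A logarithmic condition on $T$ cannot be avoided: for
  variance-gamma noise the semigroup of strong solutions is not strong
  Feller at any time. The main tool is a H\"ormander estimate whose
  constant is almost exponential in the number of brackets.
\end{abstract}

\section{Introduction}
This work concerns the smoothing and ergodic properties of the
stochastic Navier--Stokes equations on $\mathbb{T}^3=\R^3/2\pi\Z^3$,
\begin{equation}\label{eq:ns}
dX_t=\bigl(\nu\Delta X_t+B(X_t,X_t)\bigr)\,dt+Q\,dZ_t,\qquad X_0=x,
\end{equation}
with highly degenerate noise. Here $\nu>0$ is arbitrary, $B$ is the
usual nonlinearity, and $Q$ is a linear map from $\R^d$ onto the space
of real divergence-free fields whose spectrum lies in a finite
symmetric set $\K\subset\Z^3\setminus\{0\}$. The noise is
$Z=W\circ T+\xi$, where $W$ is a standard Wiener process in $\R^d$,
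$T$ is a subordinator with Laplace exponent $\Phi$, and $\xi$ is an
arbitrary L\'evy process. The three processes are independent, and the
choice $T_t=t$, $\xi=0$ is allowed. Our hypotheses are the following.
\begin{itemize}
\item[(H1)] The set $\K$ generates the group $\Z^3$.
\item[(H2)] $\liminf_{\lambda\to\infty}\Phi(\lambda)/(\log\lambda)^{65}>0$.
\end{itemize}
We show that the semigroup of strong solutions, killed at their
possible blow-up time, is strong Feller (Theorem~\ref{thm:SF}). From
this we deduce that the laws of all Leray solutions are equivalent to
one fixed measure at almost every time (Theorem~\ref{thm:Leray}). We
also deduce that every Markov solution has at most one invariant
measure, and is exponentially mixing in total variation as soon as $Z$
has a positive moment (Theorem~\ref{thm:Markov}). Hypothesis (H1) is
necessary for the strong Feller property. So is a hypothesis of the
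form (H2), since the property fails at all times when
$\Phi(\lambda)=o((\log\lambda)^{3/2})$ (Theorem~\ref{thm:fail}). We do
not determine the critical power of the logarithm. Nor do we decide
whether different Markov solutions have the same invariant measure.

The starting point is the paper of Kusuoka and Marinelli \cite{KM}.
They prove the strong Feller property for equations in $\R^d$ driven
by $W\circ T+\xi$, under a condition on the negative moments of $T$.
Their proof treats the drift as a perturbation by Duhamel's formula,
so the noise has to act in every direction. In \eqref{eq:ns} the
situation is the opposite one: in all but finitely many directions the
smoothing can only come from the drift.

For Wiener noise acting on all modes, Da Prato and Debussche
\cite{DPD} constructed a strong Feller, ergodic transition semigroup
for the three-dimensional equations. Flandoli and Romito \cite{FR} and
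Romito \cite{Ro08} showed that all Markov selections are then strong
Feller and uniquely ergodic, with equivalent invariant measures.
Romito and Xu \cite{RX} and Albeverio, Debussche and Xu \cite{ADX}
allowed finitely many modes to be \emph{unforced}. The case of
finitely many \emph{forced} modes is described in \cite{RX} as open,
and as hardly within reach of the method used there. What is known in
that case includes ergodicity of the Galerkin approximations
\cite{Ro04}, approximate controllability \cite{Ne,Sh06} (by the method
of \cite{AS}), and properties of the support and of the
finite-dimensional projections of stationary measures \cite{Sh07}.
Theorem~\ref{thm:Markov} solves the problem raised in \cite{RX}.

In two dimensions, unique ergodicity with finitely many forced modes
is due to Hairer and Mattingly \cite{HM06,HM11}, and to Peng, Zhai and
Zhang \cite{PZZ} for subordinated noise. These works follow the
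linearized flow over an unbounded time interval. This is not possible
in three dimensions, where the smoothing has to be completed before
the solution has had time to become singular. For the strong Feller
property of a one-dimensional heat equation with scalar Wiener noise,
obtained from control theory, see \cite{LX}.

Our proof has two main steps. The first is finite-dimensional. We show
that a direction reached by $n$ Lie brackets is seen by the Malliavin
matrix with a strength that is almost exponential in $n$. Lower bounds
on cones of directions go back to \cite{HM06,MP}, and bounds for a
fixed number of brackets to \cite{KS}. Iterating a lemma of Norris
type, however, loses a power at each bracket, which is far too much
here. We use instead a doubling argument for an auxiliary control
problem, and then analytic continuation in a single Gaussian variable.
As in \cite{KM,Zh}, we argue conditionally on $T$. In the second step,
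the regularized integration by parts of \cite{HM06} gives, for a
truncation $\tilde P_\delta$ of the transition operator,
\begin{equation}\label{eq:step}
\|D\tilde P_\delta\varphi\|_\infty\le
\exp(\delta^{-4/5})\,\|\varphi\|_\infty+\tfrac12\|D\varphi\|_\infty .
\end{equation}
Since $4/5<1$, this inequality can be iterated infinitely many times
within an arbitrarily short time, at a finite total cost. The
iteration is modelled on the proof of null controllability of the heat
equation by Lebeau and Robbiano \cite{LR}.

Section~\ref{sec:prel} contains notation and auxiliary facts. The
finite-dimensional estimate is proved in Section~\ref{sec:horm}, and
the strong Feller property in Section~\ref{sec:main}.
Section~\ref{sec:weak} deals with weak solutions and ergodicity, and
Section~\ref{sec:fail} with subordinators having few small jumps.

\section{Preliminaries}\label{sec:prel}
\subsection{Notation and terminology}
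Let $H$ be the space of real divergence-free fields in
$L_2(\mathbb{T}^3)$ with zero mean, with scalar product
$(\cdot,\cdot)$ and norm $|\cdot|$. The symbol $|\cdot|$ also denotes
Euclidean norms, and $\BB$ is the closed unit ball of $\R^d$. Let
$V=H\cap H^1(\mathbb{T}^3)$, with scalar product
$\ip{u}{v}=(\nabla u,\nabla v)$ and norm $\|\cdot\|$. The subspace of
fields with spectrum in $\{|k|\le N\}$ is $V_N$, and $\Pi_N$ is the
orthogonal projection onto it. We take $B(u,v)$ to be the Leray
projection of $-\frac12(u\cdot\nabla v+v\cdot\nabla u)$, and we set
$b(u)=\nu\Delta u+B(u,u)$. Since $V\hookrightarrow L_6$ and
$L_{3/2}\hookrightarrow H^{-1/2}$,
\begin{equation}\label{eq:B}
\|B(u,v)\|_{H^{-1/2}}\le C\|u\|\,\|v\|.
\end{equation}
Replacing $(Q,Z)$ by $(Q/c,cZ)$ changes $\Phi(\lambda)$ into
$\Phi(c^2\lambda)$. We may therefore assume $\|Qz\|\le|z|$.

For a finite signed measure, $\|\mu\|_{\TV}$ is the supremum of
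$\int\varphi\,d\mu$ over Borel functions with
$\|\varphi\|_\infty\le1$. On $V$ it suffices to take $\varphi$ in
$C_b^1(V)$, the space of bounded functions with bounded continuous
Fr\'echet derivative. A sub-Markovian operator is \emph{strong Feller}
if it maps bounded Borel functions to continuous ones. The letters $c$
and $C$ denote positive constants that may change from line to line.

\subsection{Subordinators}\label{ssec:sub}
We have $\E e^{-\lambda T_t}=e^{-t\Phi(\lambda)}$, where
$\Phi(\lambda)=c_0\lambda+\int(1-e^{-\lambda s})\,m(ds)$, $c_0\ge0$,
and $m$ is the L\'evy measure of $T$. Put $Z_t^*=\sup_{s\le t}|Z_s|$.
For $t,r\in\,]0,1]$ and $\theta>0$,
\begin{equation}\label{eq:tails}
\P(Z^*_t>r)\le Ct/r^2,\qquad
\P(T_t<\theta)\le\exp\bigl(1-t\Phi(1/\theta)\bigr).
\end{equation}
The first bound follows from Doob's inequality after removing the
jumps larger than one. The second is Chebyshev's inequality.

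If $\Phi$ is unbounded, then $T$ is strictly increasing. In that case
we associate to a finite partition $t_0<t_1<\cdots$ the quantities
\[
\Theta_i=T_{t_i}-T_{t_{i-1}},\qquad G_i=W_{T_{t_i}}-W_{T_{t_{i-1}}},\qquad
r_i(t)=\frac{T_{t\wedge t_i}-T_{t\wedge t_{i-1}}}{\Theta_i}.
\]
Thus $dr_i$ is a probability measure on $]t_{i-1},t_i]$.
Conditionally on $(T,\xi)$, the process $Z$ is Gaussian, the $G_i$ are
independent with laws $N(0,\Theta_iI)$, and
\begin{equation}\label{eq:cov}
\operatorname{Cov}(Z_t,G_i)=\Theta_i\,r_i(t)\,I .
\end{equation}
In particular, $Z^\circ=Z-\sum_iG_ir_i$ is conditionally independent
of $G=(G_i)$.

\subsection{Strong solutions}
Let $x\in V$ and let $\omega$ be a c\`adl\`ag path in $\R^d$ with
$\omega_0=0$. The strong solution driven by $\omega$ is the function
$u$ such that $v=u-Q\omega$ is continuous in $V$ and
\begin{equation}\label{eq:mild}
u_t=e^{\nu t\Delta}x+Q\omega_t
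+\nu\int_0^te^{\nu(t-s)\Delta}\Delta Q\omega_s\,ds+\mathcal{B}(u,u)_t,
\end{equation}
where $\mathcal{B}(u,u')_t=\int_0^te^{\nu(t-s)\Delta}B(u_s,u'_s)\,ds$.
By \eqref{eq:B},
\begin{equation}\label{eq:heatB}
\|e^{\nu t\Delta}B(u,v)\|\le Ct^{-3/4}\|u\|\,\|v\|.
\end{equation}
The contraction principle therefore gives a unique maximal solution
$u_t=\Psi_t(x,\omega)$, $t<\zeta(x,\omega)$, whose norm is unbounded
near $\zeta$ if $\zeta<\infty$. Since $Z$ has stationary independent
increments,
\[
P_t\varphi(x)=\E\bigl[\varphi(\Psi_t(x,Z))\,;\ t<\zeta(x,Z)\bigr]
\]
defines a sub-Markovian semigroup on $V$. Its kernel is denoted by
$P_t(x,\cdot)$.

The next two lemmas are variants of classical facts: spatial
analyticity \cite{FT}, stability, and backward uniqueness \cite{BT}.
For $\delta\le1$ and $a\in\{0,\delta^{-1/2}\}$, let $\mathcal{X}_a$ be
the space of Borel functions $u:[0,\delta]\to V$ with finite norm
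$\sup_t\|e^{at|\nabla|}u_t\|$. Paths $\omega$ are measured in the
supremum norm on $[0,\delta]$.

\begin{lemma}\label{lm:local}
  For every $R\ge1$ there are $C$ and $\delta_0>0$ such that the
  following holds for $\delta\le\delta_0$. On the set
  $\{\|x\|<3R,\ \|\omega\|_\infty<3\}$ one has $\zeta>\delta$, the map
  $(x,\omega)\mapsto\Psi(x,\omega)\in\mathcal{X}_a$ is smooth, and it
  is bounded by $C$ together with its first two derivatives. Moreover,
  \[
  \sup_{t\le\delta}\|\Psi_t\|\le\|x\|+\|\omega\|_\infty+C\delta^{1/4},
  \qquad \|D_x\Psi_\delta-e^{\nu\delta\Delta}\|\le C\delta^{1/4}.
  \]
\end{lemma}
\begin{proof}
  The product estimate behind \eqref{eq:B} can be applied to the
  functions whose Fourier coefficients are the moduli of those of $u$
  and $v$. As $e^{as|k|}\le e^{as|j|}e^{as|k-j|}$, it remains true
  with the weight $e^{as|\nabla|}$ in all three norms. Furthermore,
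  $e^{at|k|-\nu t|k|^2/2}\le e^{1/(2\nu)}$ for $t\le\delta$. Hence
  $\mathcal{B}$ is a bilinear map on $\mathcal{X}_a$ of norm at most
  $C\delta^{1/4}$. The other terms on the right of \eqref{eq:mild} are
  linear in $(x,\omega)$ and bounded in $\mathcal{X}_a$ uniformly in
  $\delta$, because $\K$ is finite. For small $\delta$ the contraction
  principle and the implicit function theorem apply, and
  $I-2\mathcal{B}(u,\cdot)$ has an inverse of norm at most $2$. All
  the bounds follow from \eqref{eq:mild} and its first two
  derivatives.
\end{proof}

Given $t>0$, we call $(x,\omega)$ \emph{$R$-bounded} if
$\zeta(x,\omega)>t$ and $\|\Psi_s(x,\omega)\|\le R$, $|\omega_s|\le R$
for all $s\le t$.

\begin{lemma}\label{lm:stab}
  Fix $t>0$. In \emph{(ii)} and \emph{(iii)}, $C$ depends on $t$ and $R$.
  \begin{itemize}
  \item[\emph{(i)}] Let $\zeta(x,\omega)>t$, let $x_n\to x$ in $V$,
    and let $\omega^n$ be uniformly bounded on $[0,t]$ with
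    $\omega^n\to\omega$ in $L_1(0,t)$. Then $\zeta(x_n,\omega^n)>t$
    for large $n$, and
    $\Psi(x_n,\omega^n)-Q\omega^n\to\Psi(x,\omega)-Q\omega$ in
    $C([0,t];V)$.
  \item[\emph{(ii)}] If $(x,\omega)$ and $(x,\omega')$ are
    $R$-bounded, then
    \[
    |\Psi_t(x,\omega)-\Psi_t(x,\omega')|\le
    C\bigl(\|\omega-\omega'\|_{L_2(0,t)}+|\omega_t-\omega'_t|\bigr).
    \]
  \item[\emph{(iii)}] If $(x,\omega)$ and $(x+h,\omega)$ are
    $R$-bounded and $h\ne0$, then
    \[
    |\Psi_t(x+h,\omega)-\Psi_t(x,\omega)|\ge
    \exp\bigl(-C\|h\|^2/|h|^2\bigr)\,|h|.
    \]
  \end{itemize}
\end{lemma}
\begin{proof}
  (i) As long as $\|v^n-v\|\le1$, \eqref{eq:mild}, \eqref{eq:heatB}
  and H\"older's inequality give
  \[
  \|v^n_s-v_s\|\le\|x_n-x\|+C\|\omega^n-\omega\|_{L_5(0,t)}
  +C\int_0^s(s-r)^{-3/4}\|v^n_r-v_r\|\,dr .
  \]
  The claim follows from the singular Gronwall lemma.

  (ii) The difference $w=v-v'$ satisfies
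  \[
  \tfrac12\tfrac{d}{ds}|w|^2+\nu\|w\|^2\le
  C|\omega-\omega'|\,|w|+C|w|^{1/2}\|w\|^{3/2},
  \]
  and we conclude by the inequalities of Young and Gronwall.

  (iii) Let $u,u'$ be the two solutions. Since
  $|B(u,u)|\le C\|u\|^{3/2}|\Delta u|^{1/2}$, the energy estimate in
  $V$ gives $\int_0^t(|\Delta u|^2+|\Delta u'|^2)\,ds\le C$. The
  difference $w=u'-u$ solves $\dot w=\nu\Delta w+g$ with
  $g=B(u+u',w)$. Here $|g|\le k\|w\|$, where $k=C|\Delta(u+u')|$ is
  bounded in $L_2(0,t)$. As long as $w\neq0$, the quotient
  $q=\|w\|^2/|w|^2\ge1$ satisfies
  \[
  \frac{\dot q}2=\frac{-\nu|\Delta w+qw|^2-(g,\Delta w+qw)}{|w|^2}
  \le\frac{k^2q}{4\nu},\qquad
  \frac{d}{ds}\log|w|\ge-\nu q-k\sqrt q .
  \]
  The first inequality gives $q_s\le Cq_0$. The second then shows that
  $w$ does not vanish, and gives the claim.
\end{proof}

\subsection{Bounded analytic functions}
We use two classical inequalities for polynomials. By Markov's
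inequality, $\max_{[0,1]}|p'|\le2r^2\max_{[0,1]}|p|$ if $\deg p\le r$.
By P\'olya's inequality, if $p$ is monic of degree $r\ge1$, then
$\{\lambda\in\R:|p(\lambda)|\le\eta^r\}$ has measure at most $4\eta$.
They have the following standard consequences.

\begin{lemma}\label{lm:an}
  Let $\mathbb{D}=\{\lambda\in\mathbb{C}:|\lambda|<4\}$ and $\Lambda\ge1$.
  \begin{itemize}
  \item[\emph{(i)}] Let $g$ be holomorphic on $\mathbb{D}$, with
    $|g|\le1$ and $\max_{|\lambda|\le1}|g|\ge e^{-\Lambda}$. For
    $0<\varepsilon\le1/2$, the set
    $\{\lambda\in[-1,1]:|g(\lambda)|<\varepsilon^{50\Lambda}\}$ has
    measure at most $\varepsilon$.
  \item[\emph{(ii)}] Let $\Lambda\in\N$ and let $g$ be holomorphic on
    $\mathbb{D}^2$, with $|g|\le1$. If $|g|\le S$ on $[0,1]^2$ for
    some $S\ge e^{-\Lambda}$, then $|\partial_1g(0)|\le4\Lambda^2S$
    and $|\partial_1\partial_2g(0)|\le8\Lambda^4S$.
  \end{itemize}
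\end{lemma}
\begin{proof}
  (i) Let $\lambda_1,\dots,\lambda_r$ be the zeros of $g$ of modulus
  at most $2$. Write $g=g_1\prod_i\beta_i$, where
  $\beta_i(\lambda)=4(\lambda-\lambda_i)/(16-\bar\lambda_i\lambda)$.
  Then $|g_1|\le1$, and for $|\lambda|\le1$ we have
  $\frac29|\lambda-\lambda_i|\le|\beta_i(\lambda)|\le\frac67$. Hence
  $r\le7\Lambda$. Harnack's inequality for $-\log|g_1|$ in
  $\{|\lambda|<2\}$ gives $|g_1|\ge e^{-9\Lambda}$ on the unit disc.
  By P\'olya's inequality with $\eta=\varepsilon/4$, outside a subset
  of $[-1,1]$ of measure at most $\varepsilon$ we have
  $|g|\ge e^{-9\Lambda}(\varepsilon/18)^{7\Lambda}\ge\varepsilon^{50\Lambda}$.

  (ii) Let $p$ be the Taylor polynomial of $g$ of degree $\Lambda$ in
  each variable. By Cauchy's estimates, $|g-p|\le4^{-\Lambda}\le S$ on
  $[0,1]^2$. Now apply Markov's inequality to $p$ in each variable.
\end{proof}

\section{A quantitative H\"ormander estimate for subordinated noise}
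\label{sec:horm}
In this section $(E,\ip{\cdot}{\cdot})$ is a Euclidean space,
$f:E\to E$ is a polynomial map of degree at most two, and
$Q:\R^d\to E$ has norm at most one. On the complexification of $E$ we
use the Hermitian norm, while the scalar product and the transpose are
extended bilinearly. Put $f_z=f(\cdot+Qz)$ and $[f,U]=DU\,f-Df\,U$.
Let $\HH_n$ be the set of vector fields
\begin{equation}\label{eq:U}
U=[f_{z_1},[f_{z_2},\dots,[f_{z_r},Qa]\dots]],\qquad
0\le r\le n,\quad a,z_1,\dots,z_r\in\BB .
\end{equation}

\subsection{A stable lower bound for the controlled equation}
A \emph{control} of duration $t$ is a Borel map $\omega:[0,t]\to\BB$.
Given $x,\psi\in E$, let $p^\omega=(v^\omega,\psi^\omega)$ solve
\begin{equation}\label{eq:ctrl}
\dot v=f(v+Q\omega),\qquad\dot\psi=-Df(v+Q\omega)^\top\psi,\qquad
p^\omega_0=(x,\psi).
\end{equation}
Let $n\in\N$ and $\kappa,\tau\in\,]0,1]$. Let $\Lambda$ and $L$ be
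integers such that
\begin{equation}\label{eq:par}
\Lambda\ge C_*\bigl(\log(1/\kappa)+n\log(4n/\tau)\bigr),\qquad
L\ge C_*\Lambda^6,
\end{equation}
where $C_*$ is a large absolute constant, and set $\ell=\tau/L$. The
point of the next lemma is that an exponentially small lower bound
survives perturbations of the control that are only polynomially
small.

\begin{lemma}\label{lm:det}
  Assume that $\|f\|,\|Df\|\le1/(20\tau)$ on the complex ball of
  radius $10$ about $x$, that $\|\psi\|\le1/2$, and that
  $|\ip{\psi}{U(x)}|\ge\kappa/40$ for some $U\in\HH_n$. Then there are
  $a\in\BB$, an integer $0\le i<L$, and a control $h$ of duration
  $\tau$, with constant value $h_q$ on each interval
  $[q\ell,(q+1)\ell[$ and with $|h_0|=1$, such that
  \[
  \ip{\psi^\omega_t}{Qa}\ge e^{-2\Lambda}\qquad
  \forall t\in[i\ell,(i+1)\ell]
  \]
  for every control $\omega$ of duration $\tau$ with
  $\|\omega-h\|_{L_1}\le4\ell$.
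\end{lemma}
\begin{proof}
  Write $U$ as in \eqref{eq:U}. For a control $\omega$ of duration
  $t\le\tau$, put $F(\omega)=\ip{\psi^\omega_t}{Qa}$. Let $S(t)$ be
  the supremum of $|F|$ over controls of duration at most $t$. We
  write $*$ for concatenation, $(z,s)$ for the constant control $z$ of
  duration $s$, and $\LL_z$ for the corresponding vector field on
  $E\times E$ in \eqref{eq:ctrl}. All constants in this proof are
  absolute.

  The system \eqref{eq:ctrl} also makes sense for complex-valued
  $\omega$, and for constant pieces of complex duration. Suppose that
  $|\omega|\le9$ and that the moduli of the durations add up to at
  most $9\tau$. Then $\|v^\omega-x\|\le9/20$ and
  $\|\psi^\omega\|\le e^{9/20}/2<1$. In this range, therefore,
  \begin{equation}\label{eq:hol}
  \text{$|F|\le1$, and $F$ depends holomorphically on the parameters.}
  \end{equation}

  \emph{Step 1: $S(\tau/2)\ge e^{-\Lambda}$.} For any vector field
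  $U'$ one has $\LL_z\ip{\psi}{U'(v)}=\ip{\psi}{[f_z,U'](v)}$. Hence
  the function
  \[
  \mathcal{F}(y)=F\bigl((z_1,\tfrac{\tau}{2n}y_1)*\cdots*
  (z_r,\tfrac{\tau}{2n}y_r)\bigr)
  \]
  satisfies
  $\partial_1\cdots\partial_r\mathcal{F}(0)=(\tau/2n)^r\ip{\psi}{U(x)}$.
  If $\mathcal{F}_r$ is the homogeneous part of degree $r$ of its
  Taylor series, this derivative equals
  $\sum_{y\in\{0,1\}^r}(-1)^{r-\sum y_j}\mathcal{F}_r(y)$. By Cauchy's
  estimate there is thus $y\in\{0,1\}^r$ such that
  \[
  \max_{|\lambda|\le1}|\mathcal{F}(\lambda y)|\ge|\mathcal{F}_r(y)|
  \ge\frac\kappa{40}\Bigl(\frac\tau{4n}\Bigr)^n .
  \]
  On the other hand, $|\mathcal{F}(\lambda y)|\le S(\tau/2)$ for
  $\lambda\in[0,1]$. The claim follows from \eqref{eq:hol},
  Lemma~\ref{lm:an}(i) with $\varepsilon=1/2$, and \eqref{eq:par}.

  \emph{Step 2: bounds on derivatives relative to the supremum.} Let
  $\sigma=\tau/(6\Lambda)$. The function $S$ is nondecreasing, and
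  $e^{-\Lambda}\le S(\tau/2)\le S(\tau)\le1$. Hence there is
  $t_*\in[\tau/2,\tau-3\sigma]$ with $S(t_*+3\sigma)\le eS(t_*)$. Put
  $S_*=S(t_*)$.

  Let $\omega_1,\omega_2$ be controls of total duration at most
  $t_*+\sigma$, and let $p$ be the endpoint of $p^{\omega_1}$. For
  $p'$ near $p$, let $g(p')$ be the final value of $\ip{\psi}{Qa}$
  when \eqref{eq:ctrl} is run from $p'$ with the control $\omega_2$.
  The function
  \[
  (\lambda_1,\lambda_2)\mapsto
  F\bigl(\omega_1*(z,\sigma\lambda_1)*(z',\sigma\lambda_2)*\omega_2\bigr),
  \qquad z,z'\in\BB,
  \]
  is bounded by $eS_*$ on $[0,1]^2$. By \eqref{eq:hol} and
  Lemma~\ref{lm:an}(ii),
  \begin{equation}\label{eq:ins}
  |\LL_zg(p)|\le C\Lambda^3S_*/\tau,\qquad
  |\LL_z\LL_{z'}g(p)|\le C\Lambda^6S_*/\tau^2 .
  \end{equation}
  Since $z\mapsto\LL_zg(p)$ is a polynomial of degree at most two, the
  first bound also gives
  $|\LL_zg(p)-\LL_{z'}g(p)|\le C\Lambda^3S_*|z-z'|/\tau$.

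  Let $\omega,\omega'$ be controls of durations
  $t\le t'\le t_*+\sigma$. The Lipschitz function
  $s\mapsto F(\omega|_{[0,s]}*\omega'|_{[s,t]})$ has derivative
  $(\LL_{\omega_s}-\LL_{\omega'_s})g_s(p^\omega_s)$ almost everywhere,
  where $g_s$ corresponds to $\omega_2=\omega'|_{[s,t]}$. On $[t,t']$
  we use \eqref{eq:ins} with empty $\omega_2$. This gives
  \begin{equation}\label{eq:lip}
  |F(\omega)-F(\omega')|\le C\Lambda^3S_*\tau^{-1}
  \bigl(\|\omega-\omega'\|_{L_1(0,t)}+t'-t\bigr).
  \end{equation}

  \emph{Step 3: construction of $h$.} Changing the sign of $a$ if
  necessary, choose a control of duration at most $t_*$ with
  $F\ge0.9\,S_*$. Extend it by zero to a duration $i\ell\le t_*+\ell$,
  with $i\ge1$, adding a time at most $\ell$. Note that
  $2\ell\le\sigma$. By \eqref{eq:lip}, the extension changes $F$ by at
  most $C\Lambda^3S_*/L$.

  We now make the control constant on the intervals
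  $I=[q\ell,(q+1)\ell[$, one at a time. Let $\omega$ be the current
  control, let $p=p^\omega_{q\ell}$, and let $g$ correspond to the
  part of $\omega$ after $I$. Then
  \[
  F(\omega)=g(p)+\int_I\LL_{\omega_s}g(p)\,ds
  +\int_I\int_{q\ell}^s\LL_{\omega_{s'}}\LL_{\omega_s}g(p^\omega_{s'})\,ds'\,ds .
  \]
  By \eqref{eq:ins}, the last term is at most $C\Lambda^6S_*/L^2$ in
  modulus, whatever the values of $\omega$ on $I$. Replace these
  values by a maximizer of $z\mapsto\LL_zg(p)$ on $\BB$. This does not
  change $p$ or $g$, so $F$ decreases by at most $C\Lambda^6S_*/L^2$.

  After at most $L$ replacements we have a step function with
  $F\ge(0.9-C\Lambda^6/L)S_*$. Change its first value to a unit
  vector, extend it by zero to $[0,\tau]$, and call the result $h$.
  For $\omega$ and $t$ as in the statement, \eqref{eq:lip} yields
  \[
  F(\omega|_{[0,t]})\ge(0.9-C\Lambda^6/L)S_*\ge S_*/2\ge e^{-2\Lambda}.
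  \qedhere
  \]
\end{proof}

\subsection{The stochastic equation}
Assume that $\Phi$ is unbounded, and let $M\in\N$. Consider
\begin{equation}\label{eq:sde}
Y_t=x_0+\int_0^tf(Y_s)\,ds+QZ_t,\qquad 0\le t\le M\tau,
\end{equation}
and let $J_{s,t}$ be the propagator of $\dot\eta=Df(Y)\eta$. We use
the notation of \S\ref{ssec:sub} for the partition $t_i=i\tau/L^2$,
$0\le i\le ML^2$. The derivative of $Y_{M\tau}$ with respect to the
noise path, in the direction $a\,r_i$, is $\bar A_ia$, where
\[
\bar A_i=\int J_{s,M\tau}\,Q\,dr_i(s):\R^d\to E .
\]

\begin{thm}\label{thm:horm}
  Let $\Pi$ be an orthogonal projection in $E$ and let
  $\theta\in\,]0,1]$. Assume \eqref{eq:par} and
  \begin{itemize}
  \item[\emph{(a)}] $\|f\|,\|Df\|\le1/(100M\tau)$ on the complex ball
    of radius $12$ about $x_0$;
  \item[\emph{(b)}] $\max_{U\in\HH_n}|\ip{\psi}{U(x)}|\ge\kappa\|\Pi\psi\|$
    for all $x,\psi\in E$;
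  \item[\emph{(c)}] $2\,\P(Z^*_\tau>1/L)+L\,\P(T_{\tau/L^2}<\theta)\le1/4$.
  \end{itemize}
  Put $\varrho=(\theta/64L)^{50\Lambda}$. On the event
  $\{Z^*_{M\tau}\le1\}$ the solution exists and $\|Y_t-x_0\|\le2$. On
  the same event, outside a set of probability at most
  $(3/\varrho)^{\dim E}\,2^{-M}$,
  \[
  \max_i|\bar A_i^\top\phi|\ge\varrho\qquad
  \text{for all $\phi\in E$ with $\|\phi\|\le1$ and $\|\Pi\phi\|\ge1/8$.}
  \]
\end{thm}
\begin{proof}
  The first assertion is immediate from (a). For the same reason, as
  long as $Z^*\le1$, the solutions of $\dot\psi=-Df(Y)^\top\psi$
  satisfy $\|\psi_s-\psi_{s'}\|\le(e^{1/100}-1)\|\psi_{s'}\|$. Let
  \[
  \Sigma=\{\psi\in E:\|\psi\|\le2/5,\ \|\Pi\psi\|\ge1/30\}.
  \]
  Fix a deterministic $\psi_0\in\Sigma$. The process $\psi$ is then
  adapted, and $\|\psi_s\|\le1/2$, $\|\Pi\psi_s\|\ge1/40$ as long as
  $Z^*_s\le1$. We claim that
  \begin{equation}\label{eq:one}
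  \P\Bigl(Z^*_{M\tau}\le1,\
  \max_i\Bigl|\int Q^\top\psi_s\,dr_i(s)\Bigr|<\varrho\Bigr)\le2^{-M}.
  \end{equation}
  Consider a window $[j\tau,(j+1)\tau]$ and condition on a past with
  $Z^*_{j\tau}\le1$. It suffices to show that, with conditional
  probability at least $1/2$, one of the integrals belonging to this
  window has modulus at least $\varrho$.

  Shift time so that the window is $[0,\tau]$, and keep the letters
  $Z,T,\xi$ for the increments of the processes, which are independent
  of the past. In the window, $(Y-QZ,\psi)$ solves \eqref{eq:ctrl}
  with $\omega=Z$. Its initial point is fixed, and by (a) and (b) it
  satisfies the hypotheses of Lemma~\ref{lm:det}. Let $a,i,h$ be given
  by that lemma. With $h_{-1}=0$, define
  \[
  c_q=(1-L^{-1})(h_q-h_{q-1}),\qquad k=\sum_{q=0}^{L-1}c_q\,r_{qL+1}.
  \]
  On $[q\ell,(q+1)\ell]$ the function $k/(1-L^{-1})$ is a convex
  combination of $h_{q-1}$ and $h_q$, and it equals $h_q$ after time
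  $q\ell+\ell/L$. Therefore $\|k\|_\infty=1-L^{-1}$ and
  $\|k-h\|_{L_1}\le3\ell$. Set
  \[
  \alpha^2=\sum_q\frac{|c_q|^2}{\Theta_{qL+1}},\qquad
  \gamma=\frac1{\alpha^2}\sum_q\frac{c_q\cdot G_{qL+1}}{\Theta_{qL+1}},\qquad
  Z^\perp=Z-\gamma k .
  \]
  Conditionally on $(T,\xi)$, the variable $\gamma$ has law
  $N(0,\alpha^{-2})$, and by \eqref{eq:cov} it is independent of
  $Z^\perp$. In particular, $Z^\perp-\gamma k$ has the same law as
  $Z=Z^\perp+\gamma k$. By (c), with probability at least $3/4$ both
  of these paths are bounded by $1/L$ and all $\Theta_{qL+1}\ge\theta$.
  In that case $|\gamma|\le1$ and
  \begin{equation}\label{eq:good}
  \|Z^\perp\|_\infty\le1/L,\qquad\alpha\le2\sqrt{L/\theta}.
  \end{equation}

  Now condition on values of $(T,\xi,Z^\perp)$ for which
  \eqref{eq:good} holds, and put
  \[
  g(\lambda)=\int\bigl\langle\psi^{Z^\perp+\lambda k}_s,Qa\bigr\rangle\,
  dr_{iL+1}(s).
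  \]
  By \eqref{eq:hol}, $g$ is holomorphic and bounded by one on
  $\mathbb{D}$. The path $Z^\perp+k$ is a control at $L_1$-distance at
  most $4\ell$ from $h$, so $g(1)\ge e^{-2\Lambda}$. We apply
  Lemma~\ref{lm:an}(i) with $2\Lambda$ in place of $\Lambda$ and with
  $\varepsilon=\frac18\sqrt{\theta/L}$, so that
  $\varepsilon^{100\Lambda}=\varrho$. The density of $\gamma$ is
  bounded by $\alpha$. Hence the event
  $\{|\gamma|\le1,\ |g(\gamma)|<\varrho\}$ has conditional probability
  at most $\alpha\varepsilon\le1/4$. Since
  $g(\gamma)=a\cdot\int Q^\top\psi_s\,dr_{iL+1}(s)$, this proves
  \eqref{eq:one}.

  Finally, take a $\varrho/2$-net in $\Sigma$ with at most
  $(3/\varrho)^{\dim E}$ points, and discard the events
  \eqref{eq:one} associated with its points. Given $\phi$ as in the
  statement, let $\psi_s=\frac13J_{s,M\tau}^\top\phi$. Then
  $\psi_0\in\Sigma$, and $\psi$ stays within $2\varrho/3$ of the
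  solution that starts at a nearest point of the net. Hence
  \[
  \tfrac13\max_i|\bar A_i^\top\phi|
  =\max_i\Bigl|\int Q^\top\psi_s\,dr_i(s)\Bigr|\ge\varrho/3 .
  \qedhere
  \]
\end{proof}

\section{Smoothing for the equation (\ref{eq:ns})}\label{sec:main}
We assume (H1) and (H2) in this section and in the next one. Our aim
here is the following result.

\begin{thm}\label{thm:SF}
  For all $t>0$ and $R_0>0$ there is $C$ such that
  \[
  \|P_t(x,\cdot)-P_t(y,\cdot)\|_{\TV}\le C\,\bigl|\log\|x-y\|\bigr|^{-1/5}
  \]
  whenever $\|x\|,\|y\|\le R_0$ and $0<\|x-y\|\le1/2$. In particular,
  $P_t$ is strong Feller on $V$ for every $t>0$.
\end{thm}

\subsection{Growth of the brackets}
The interactions of Fourier modes used below are well known, see
\cite{Ne,Ro04,Sh06}. We need, in addition, to count them.

\begin{lemma}\label{lm:br}
  There is $C_1\in\N$ such that, for all large $N$, hypothesis
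  \emph{(b)} of Theorem~\ref{thm:horm} holds with $E=V_{N^3}$,
  $f=\Pi_{N^3}b$, $\Pi=\Pi_N$, $n=C_1N$ and $\kappa=C_1^{-N}$.
\end{lemma}
\begin{proof}
  Let $\mathscr{C}_n$ be the complex absolutely convex hull of the
  fields
  \[
  B(Qz_1,B(Qz_2,\dots,B(Qz_r,Qa)\dots)),\qquad r\le n,\quad a,z_j\in\BB .
  \]
  For $n=C_1N$ and $N$ large, these fields belong to $V_{N^3}$. For a
  constant vector field $e$ one has
  $[f_z,e]-[f_{-z},e]=-4\Pi_{N^3}B(Qz,e)$. By induction, every element
  of $\mathscr{C}_n$, regarded as a constant vector field, is an
  absolutely convex combination of elements of $\HH_n$. Write $e_k$
  for the exponential with wave vector $k$. Since $V_N$ has dimension
  $O(N^3)$, it suffices to prove that
  \begin{equation}\label{eq:reach}
  a\,e_k\in C^{|k|}\,\mathscr{C}_{\lceil C|k|\rceil}
  \qquad\text{for all $k\ne0$ and all unit vectors $a\perp k$.}
  \end{equation}

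  Let $k,l$ be non-parallel, $a\perp k$ and $c\perp l$. Then
  $B(ae_k,ce_l)=-\frac i2\beta(a,c)e_{k+l}$, where $\beta(a,c)$ is the
  projection of $(a\cdot l)c+(c\cdot k)a$ onto $(k+l)^\perp$. Put
  $s=|k\times l|\ge1$, $\mathsf{n}=k\times l/s$, and
  $j'=\mathsf{n}\times j$ for $j$ in the plane of $k$ and $l$. Since
  $k'\cdot l=-l'\cdot k=s$, we have $\beta(\mathsf{n},\mathsf{n})=0$ and
  \begin{equation}\label{eq:beta}
  \beta(k',\mathsf{n})=-\beta(\mathsf{n},l')=s\,\mathsf{n},\qquad
  \beta(k',l')=s\,\frac{|l|^2-|k|^2}{|k+l|^2}\,(k+l)' .
  \end{equation}
  Call the step $k\to k+l$ \emph{admissible} if $l\in\K$,
  $k\times l\ne0$ and $|k|\ne|l|$. For such steps
  $\bigl||l|^2-|k|^2\bigr|\ge c|k|\,|k+l|$. By \eqref{eq:beta}, if
  $K\mathscr{C}_r$ contains $ae_k$ for all unit $a\perp k$, then
  $CK\mathscr{C}_{r+1}$ contains $ae_{k+l}$ for all unit $a\perp k+l$.
  Here $C$ does not depend on $k$.

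  Let $\rho=\max_{l\in\K}|l|$. If $|k|>3\rho$ and $l\in\K$, then $k+l$
  is reached from $k$ in at most three admissible steps. Indeed, if
  $l$ is parallel to $k$, choose $j\in\K$ not parallel to $k$ and use
  $k\to k+j\to k+j+l\to k+l$. By (H1), there is therefore a cube
  $\mathcal{Q}$ centred at the origin such that each $k\notin\mathcal{Q}$
  leads to each of its lattice neighbours in a bounded number of
  admissible steps. Thus any $k_*\notin\mathcal{Q}$ leads to any
  $k\notin\mathcal{Q}$ in at most $C(|k_*|+|k|)$ steps. Each of the
  finitely many $k\in\mathcal{Q}\setminus\{0\}$ can be reached from
  outside $\mathcal{Q}$. To see this, choose $l\in\K$ with
  $k\times l\neq0$ and $k\cdot l\ge0$. Then all the steps
  $k+rl\to k+(r-1)l$, $r\ge1$, are admissible.

  It remains to find one $k_*\notin\mathcal{Q}$ such that all fields
  $ae_{k_*}$, $a\perp k_*$, lie in the span of some $\mathscr{C}_r$.
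  Take linearly independent $k,l,j\in\K$, and a unit vector $a_0$
  orthogonal to $k$ and $l$. Starting from $a_0e_k$, the identity for
  $\beta(\mathsf{n},l')$ produces $a_0e_{k+rl}$ for every $r\ge0$.
  Now apply \eqref{eq:beta} to the pair $(k+rl,j)$ with $r$ large.
  Since $a_0\cdot j\ne0$, the vector $a_0$ has a nonzero component in
  the plane of this pair. Hence $c\mapsto\beta(a_0,c)$ maps $j^\perp$
  onto $(k+rl+j)^\perp$, and we can take $k_*=k+rl+j$. This proves
  \eqref{eq:reach}.
\end{proof}

\subsection{A gradient estimate in small time}
Fix $R\ge1$ and a smooth function $\chi:\R\to[0,1]$ that equals one on
$]-\infty,1]$ and zero on $[2,\infty[$. For small $\delta$,
Lemma~\ref{lm:local} shows that
\[
\tilde P_\delta\varphi(x)=\chi(\|x\|/R)\,
\E\bigl[\chi(Z^*_\delta)\,\varphi(\Psi_\delta(x,Z))\bigr]
\]
defines a sub-Markovian operator that preserves $C^1_b(V)$.

\begin{prop}\label{prop:step}
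  For all sufficiently small $\delta$, inequality \eqref{eq:step}
  holds for every $\varphi\in C^1_b(V)$.
\end{prop}
\begin{proof}
  All estimates below are uniform in $\|x\|\le2R$. Let
  \[
  N=\bigl\lceil(3/\nu\delta)^{1/2}\bigr\rceil,\quad L=N^7,\quad M=N^{11},
  \quad\tau=N^{-18},\quad\theta=\exp(-N^{1/2}).
  \]
  Take $E,f,\Pi,n,\kappa$ from Lemma~\ref{lm:br}, and write
  $\bar\Pi=\Pi_{N^3}$. Let $\Lambda$ be the smallest integer allowed by
  the first inequality in \eqref{eq:par}. Then $\Lambda\le CN\log N$,
  so the second inequality holds for small $\delta$, and
  \begin{equation}\label{eq:rho}
  \log(1/\varrho)\le CN^{3/2}\log N .
  \end{equation}
  Let $t_0=\delta-M\tau\ge\delta/2$. We use the notation of
  \S\ref{ssec:sub} for the partition of $[t_0,\delta]$ into
  $ML^2=N^{25}$ intervals of length $N^{-32}$. Put $u=\Psi(x,Z)$ and
  $J=D_x\Psi_\delta(x,Z)$. Let $A_ia$ be the derivative of
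  $\Psi_\delta(x,\cdot)$ at $Z$ in the direction $a\,r_i$. Thus
  $A=(A_i)$ is the derivative of $u_\delta$ with respect to $G$ when
  $(T,Z^\circ)$ is fixed.

  \emph{Step 1: the Galerkin system.} Conditionally on a past up to
  $t_0$ with $Z^*_{t_0}\le1/2$, we apply Theorem~\ref{thm:horm} on
  $[t_0,\delta]$, with $x_0=\bar\Pi u_{t_0}$ and the noise
  $Z-Z_{t_0}$. Hypothesis (a) holds because $\|x_0\|\le C$, so that
  $\|f\|,\|Df\|\le CN^6$ on the relevant ball, while $M\tau=N^{-7}$.
  By \eqref{eq:tails} and (H2),
  \[
  \P(Z^*_\tau>1/L)\le CN^{-4},\qquad
  \P(T_{\tau/L^2}<\theta)\le\exp\bigl(1-cN^{-32}N^{65/2}\bigr).
  \]
  Hence (c) holds, and $\P(\min_i\Theta_i<\theta)\to0$ as
  $\delta\to0$. Since $\dim E\le CN^9$, \eqref{eq:rho} gives
  $(3/\varrho)^{\dim E}2^{-M}\to0$. Let $\Omega_\delta$ be the event
  on which $Z^*_\delta\le1/2$, $\min_i\Theta_i\ge\theta$, and the
  conclusions of Theorem~\ref{thm:horm} hold. Then
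  $\P(\Omega_\delta)\to1$.

  \emph{Step 2: the full equation.} We work on $\Omega_\delta$. Let
  $\eta$ and $\bar\eta$ be the derivatives of $u$ and of the Galerkin
  solution $Y$ in the direction $a\,r_i$, where $|a|\le1$. Both vanish
  at $t_0$. By Lemma~\ref{lm:local}, $u$ and $\eta$ are bounded in
  $\mathcal{X}_{\delta^{-1/2}}$. Therefore, for $t\in[t_0,\delta]$,
  \[
  \|u_t-\bar\Pi u_t\|+\|\eta_t-\bar\Pi\eta_t\|\le
  Ce^{-\sqrt\delta N^3/2}\le Ce^{-cN^2}.
  \]
  With the integral in $\mathcal{B}$ now starting at $t_0$, we have
  \[
  \bar\Pi u-Y=\bar\Pi\mathcal{B}(u+Y,u-Y),\qquad
  \bar\Pi\eta-\bar\eta=2\bar\Pi\bigl(\mathcal{B}(u-Y,\eta)
  +\mathcal{B}(Y,\eta-\bar\eta)\bigr).
  \]
  The functions $u,Y,\eta$ are bounded by $C$ in $V$, and
  $\mathcal{B}$ has norm at most $C\delta^{1/4}$. Hence $u-Y$, and
  then $\eta-\bar\eta$, are bounded by $Ce^{-cN^2}$. By
  \eqref{eq:rho}, $\|A_i-\bar A_i\|\le\varrho/2$ for small $\delta$.
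  Applying Theorem~\ref{thm:horm} to $\bar\Pi\phi$, we obtain on
  $\Omega_\delta$
  \begin{equation}\label{eq:cone}
  \phi\in V,\quad\|\phi\|\le1,\quad|A^*\phi|<\varrho/2
  \quad\Longrightarrow\quad\|\Pi_N\phi\|<1/8 .
  \end{equation}

  \emph{Step 3: integration by parts.} Let $e\in V$ be a unit vector
  and let $\beta=\varrho^2/4$. On $\{Z^*_\delta<3\}$ define, as in
  \cite{HM06},
  \[
  w=1_{\{\min_i\Theta_i\ge\theta\}}\,A^*(AA^*+\beta)^{-1}Je,\qquad
  \mathcal{R}=\beta(AA^*+\beta)^{-1}.
  \]
  By the spectral theorem, $\|\mathcal{R}\|\le1$ and
  $\|A^*\mathcal{R}\|\le\sqrt\beta/2=\varrho/4$. The vector $Je-Aw$
  equals either $\mathcal{R}Je$ or $Je$, so its norm is at most $2$.
  On $\Omega_\delta$ it equals $\mathcal{R}Je$, and \eqref{eq:cone}
  gives $\|\mathcal{R}\Pi_N\|=\|\Pi_N\mathcal{R}\|\le1/8$. There, by
  Lemma~\ref{lm:local},
  \[
  \|Je-Aw\|\le\tfrac18+e^{-\nu\delta N^2}+C\delta^{1/4}\le\tfrac14 .
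  \]
  Consequently, for small $\delta$,
  \begin{equation}\label{eq:res}
  \bigl|\E\bigl[\chi(Z^*_\delta)\,D\varphi(u_\delta)(Je-Aw)\bigr]\bigr|
  \le\tfrac12\|D\varphi\|_\infty .
  \end{equation}

  Next we condition on $(T,\xi,Z^\circ)$. Then $\chi(Z^*_\delta)w$ is
  a compactly supported Lipschitz function of the Gaussian vector $G$,
  and $D\varphi(u_\delta)Aw=w\cdot\nabla_G[\varphi(u_\delta)]$. Hence
  \[
  \E\bigl[\chi(Z^*_\delta)D\varphi(u_\delta)Aw\bigr]=
  \E\Bigl[\varphi(u_\delta)\Bigl(\chi(Z^*_\delta)\sum_i
  \frac{w_i\cdot G_i}{\Theta_i}
  -\operatorname{div}_G\bigl(\chi(Z^*_\delta)w\bigr)\Bigr)\Bigr].
  \]
  The map $G\mapsto\sum_iG_ir_i$ has norm at most $N^{25/2}$ into the
  supremum norm. By Lemma~\ref{lm:local}, the quantities $A$, $J$,
  $\chi(Z^*_\delta)$ and their first derivatives in $G$ are bounded by
  $N^C$. Thus $|w|+|\nabla_Gw|\le N^C\beta^{-2}$. Where $w\neq0$, the
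  conditional mean of $|G_i|/\Theta_i$ is at most $C\theta^{-1/2}$. By
  \eqref{eq:rho}, the last expectation is therefore bounded by
  \[
  N^C\beta^{-2}\theta^{-1/2}\|\varphi\|_\infty
  \le\exp(CN^{3/2}\log N)\,\|\varphi\|_\infty .
  \]
  Add this to \eqref{eq:res} and to the term $C\|\varphi\|_\infty$
  that comes from differentiating $\chi(\|x\|/R)$. Since
  $N\le C\delta^{-1/2}$ and $3/4<4/5$, we obtain \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SF}]
  Take $R=R_0+1$ and $\delta_j=j^{-6/5}$. For a large integer $j_0$,
  put $s_r=\sum_{j=j_0}^r\delta_j$ and $s=\lim_rs_r\le Cj_0^{-1/5}$.
  Let $\varphi\in C_b^1(V)$ with $\|\varphi\|_\infty\le1$, and let
  $\varphi_r=\tilde P_{\delta_{j_0}}\tilde P_{\delta_{j_0+1}}\cdots
  \tilde P_{\delta_r}\varphi$. Iterating \eqref{eq:step} gives
  \[
  \|D\varphi_r\|_\infty\le\sum_{j\ge j_0}2^{j_0-j}\exp(j^{24/25})
  +2^{j_0-r-1}\|D\varphi\|_\infty ,
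  \]
  so that $\limsup_r\|D\varphi_r\|_\infty\le C2^{j_0}$.

  Let $\|x\|\le R_0$. By the independence of the increments of $Z$,
  $\varphi_r(x)$ is the expectation of $\varphi(\Psi_{s_r}(x,Z))$
  multiplied by a product of cut-off factors. On the event
  $\Omega'=\{Z^*_s\le1/2\}$, Lemma~\ref{lm:local} shows that
  $\zeta>s$ and that all these factors equal one. Moreover,
  $\Psi_{s_r}\to\Psi_s$ almost surely on $\Omega'$, because $Z$ has no
  fixed time of discontinuity. Therefore
  $\limsup_r|\varphi_r(x)-P_s\varphi(x)|\le2\P(Z^*_s>1/2)\le Cs$. The
  same holds at $y$. Taking the supremum over $\varphi$, we get
  \[
  \|P_s(x,\cdot)-P_s(y,\cdot)\|_{\TV}\le Cj_0^{-1/5}+C2^{j_0}\|x-y\|.
  \]
  By the semigroup property, the left-hand side is nonincreasing in
  $s$. It is enough to treat small $\|x-y\|$, and then we choose
  $j_0=\lceil\frac12\log_2(1/\|x-y\|)\rceil$, for which $s\le t$.
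\end{proof}

\subsection{Equivalence of the transition probabilities}
We use the following controllability theorem of Shirikyan \cite{Sh06},
in the form given by Nersesyan \cite{Ne}. Assume (H1), let
$t,\varepsilon>0$, and let $u_0,u_1\in H\cap H^3$. Then there is a
force in $L_2(0,t;Q\R^d)$ for which the Navier--Stokes equations have
a solution $u\in C([0,t];H^3)$ with $u(0)=u_0$ and
$\|u(t)-u_1\|_{H^3}<\varepsilon$. From now on we write
\[
\mm=P_1(0,\cdot).
\]

\begin{coroll}\label{cor:eq}
  Every measure $P_t(x,\cdot)$, $t>0$, $x\in V$, charges all nonempty
  open subsets of $V$ and is equivalent to $\mm$. Moreover, either
  $\zeta(x,Z)=\infty$ almost surely for every $x\in V$, or
  $\P(\zeta(x,Z)\le t)>0$ for every $x\in V$ and every $t>0$.
\end{coroll}
\begin{proof}
  Let $O\subset V$ be open and nonempty. By Lemma~\ref{lm:stab}(i),
  the set $\mathcal{O}$ of paths $\omega$ with $\zeta(x,\omega)>t$ and
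  $\Psi_t(x,\omega)\in O$ is open in the supremum norm. The unforced
  solution is smooth at small positive times, so by the
  controllability theorem $\mathcal{O}$ contains a continuous path $h$.

  Fix $(T,\xi)$ and a partition $(t_i)$ of $[0,t]$. Since $T$ is
  strictly increasing, there is a piecewise linear function $g$ with
  nodes $T_{t_i}$ and values $h_{t_i}-\xi_{t_i}$. The path
  $g\circ T+\xi$ equals $h_t$ at time $t$. As the mesh tends to zero,
  it converges to $h$ boundedly and almost everywhere. By
  Lemma~\ref{lm:stab}(i), it belongs to $\mathcal{O}$ for a fine
  partition. As $W$ is uniformly close to $g$ on $[0,T_t]$ with
  positive probability, $\P(Z\in\mathcal{O}\mid T,\xi)>0$. Thus
  $P_t(x,O)>0$.

  Suppose that $P_t(x,\Gamma)=0$, and let $0<s<t$. The continuous
  function $P_s1_\Gamma$ vanishes almost everywhere for
  $P_{t-s}(x,\cdot)$, a measure of full support. Hence it vanishes
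  identically. By the semigroup property, $P_s1_\Gamma\equiv0$ for all
  $s>0$, which proves the equivalence. In the same way, $P_t1(x)=1$
  for one pair $(t,x)$ implies $P_s1\equiv1$ for all $s>0$.
\end{proof}

\begin{ex}
  Hypothesis (H2) holds for Wiener noise, where
  $\Phi(\lambda)=\lambda$, and for isotropic $\alpha$-stable noise
  with any $\alpha\in\,]0,2[$, where $\Phi(\lambda)=c\lambda^{\alpha/2}$.
  It also holds if $\int_0^1\E T_s^{-p}\,ds<\infty$ for some $p>0$;
  the case $p=1/2$ is the condition of \cite{KM}. Indeed, this
  integral is a constant multiple of
  $\int_0^\infty\lambda^{p-1}(1-e^{-\Phi(\lambda)})\Phi(\lambda)^{-1}d\lambda$,
  so its finiteness forces $\Phi(\lambda)\ge c\lambda^p$ for large
  $\lambda$. Hypothesis (H1) holds if $\K$ consists of the six unit
  vectors of $\Z^3$, in which case one can take $d=12$.
\end{ex}

\begin{rmk}
  Hypothesis (H1) is necessary. If it fails, some nontrivial
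  translation of $\mathbb{T}^3$ fixes all forced modes. The fields
  fixed by this translation form a proper closed subspace $V'$ of $V$,
  which is invariant under the dynamics. Applying
  Lemma~\ref{lm:stab}(iii) to $x$ and its translate shows that
  $P_t1_{V'}(x)=0$ for $x\notin V'$. On the other hand,
  $P_t1_{V'}(0)=P_t1(0)>0$, by the last proof with $h=0$. So
  $P_t1_{V'}$ is discontinuous.
\end{rmk}

\section{Weak solutions and ergodicity}\label{sec:weak}
\subsection{Leray solutions}
\begin{defi}
  A \emph{Leray solution} of \eqref{eq:ns} is an adapted $H$-valued
  process $X$ on a filtered space satisfying the usual conditions, on
  which $Z$ is a L\'evy process relative to the filtration, such that
  almost surely the following holds. The function $v=X-QZ$ is weakly
  continuous in $H$, is locally square integrable in $V$, solves
  $\dot v=b(X)$ in the sense of distributions, and satisfies
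  \begin{equation}\label{eq:energy}
  |v_t|^2+2\int_s^t\bigl(\nu\|X_r\|^2+(b(X_r),QZ_r)\bigr)\,dr\le|v_s|^2
  \qquad\forall t\ge s,
  \end{equation}
  for $s=0$ and for almost every $s>0$. The initial value may be
  random.
\end{defi}

Let $s$ be a time at which \eqref{eq:energy} holds and $X_s\in V$. Let
$u$ be the strong solution that starts from $X_s$ at time $s$ with the
same noise. It satisfies \eqref{eq:energy} with equality. The usual
weak--strong computation gives, for $w=X-u$,
\[
|w_t|^2+2\nu\int_s^t\|w\|^2dr\le2\int_s^t|(w\cdot\nabla u,w)|\,dr
\le C\int_s^t\|u\|\,|w|^{1/2}\|w\|^{3/2}dr .
\]
Hence $X=u$ as long as $u$ exists. Let $\mu_t$ be the law of $X_t$.
The increments of $Z$ after time $s$ are independent of $X_s$. By
Fubini's theorem, for almost every $s>0$ we thus have
\begin{equation}\label{eq:ws}
\mu_s(V)=1,\qquad\mu_{s+r}\ge\mu_sP_r\quad\forall r>0 .
\end{equation}
This also holds for $s=0$ if $X_0\in V$. Here and below, measures on
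$V$ are regarded as measures on $H$.

\begin{thm}\label{thm:Leray}
  For every Leray solution one has $\mm\ll\mu_t$ for all $t>0$, and
  $\mu_t$ is equivalent to $\mm$ for almost all $t>0$. In particular,
  the one-time laws of any two stationary Leray solutions are
  equivalent.
\end{thm}
\begin{proof}
  If $\mu_s(V)=1$, then $\mu_sP_r$ is equivalent to $\mm$ by
  Corollary~\ref{cor:eq}. The first assertion now follows from
  \eqref{eq:ws}. Since $P_r1\to1$ pointwise on $V$ as $r\to0$, we have
  $\int_0^{t}(1-\mu_sP_r(V))\,ds\to0$ for every $t$. Hence there is a
  sequence $r_n\to0$ such that $\mu_{t-r_n}P_{r_n}(V)\to1$ for almost
  every $t$. For almost every $t$, moreover, \eqref{eq:ws} holds at
  all the positive times $t-r_n$. Then $\mu_t$ is the limit in total
  variation of the measures $\mu_{t-r_n}P_{r_n}$, so $\mu_t\ll\mm$.
\end{proof}

\begin{lemma}\label{lm:lyap}
  Assume that $\E|Z_1|^p<\infty$ for some $p\in\,]0,1]$, and let
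  $g(r)=(1+r)^{p/2}$. Every Leray solution with $X_0=x\in H$ satisfies
  \[
  \E g(|X_t|^2)\le e^{-ct}g(|x|^2)+C,\qquad
  \E\int_0^1g(\|X_t\|^2)\,dt\le Cg(|x|^2),
  \]
  with constants that depend neither on $x$ nor on the solution.
\end{lemma}
\begin{proof}
  Expand $|X|^2=|v|^2+2(v,QZ)+|QZ|^2$ and integrate by parts in the
  last two terms. Then \eqref{eq:energy} says that, for almost every
  $t$, $|X_t|^2$ equals
  \[
  \mathcal{E}_t=|x|^2-2\nu\int_0^t\|X_s\|^2ds
  +2\int_0^t(X_{s-},Q\,dZ_s)+[QZ]_t-\mathcal{A}_t,
  \]
  where $\mathcal{A}\ge0$ is adapted, nondecreasing and right
  continuous. By weak lower semicontinuity of the norm,
  $|X_t|^2\le\mathcal{E}_t$ and $|X_{t-}|^2\le\mathcal{E}_{t-}$ for
  all $t$. At a jump of $Z$ of size $z$, the quantity
  $(1+\mathcal{E})^{1/2}$ therefore increases by at most $|z|$, and
  $g(\mathcal{E})$ by at most $|z|^p$. We use this bound for the jumps
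  with $|z|>1$. Between them we use
  $dg(\mathcal{E})\le g'(\mathcal{E}_-)\,d\mathcal{E}$, which holds by
  concavity. It follows that $dg(\mathcal{E}_t)$ is bounded above by
  the differential of a local martingale plus
  \[
  \bigl(g'(|X_t|^2)\,(-2\nu\|X_t\|^2+C|X_t|+C)+C\bigr)\,dt
  \le\bigl(C-c\,g(\|X_t\|^2)\bigr)\,dt .
  \]
  Since $g(\|X_t\|^2)\ge g(\mathcal{E}_t)$ for almost every $t$, both
  estimates follow by localization and Fatou's lemma.
\end{proof}

\subsection{Markov solutions}
\begin{defi}
  A \emph{Markov solution} is a family of probability measures
  $\bar P_t(x,\cdot)$ on $H$, jointly measurable in $t\ge0$ and
  $x\in H$, with the following two properties for each $x$. The
  measures $\bar P_t(x,\cdot)$, $t\geq0$, are the one-time laws of a
  Leray solution starting at $x$. For almost every $s>0$,
  \begin{equation}\label{eq:CK}
  \bar P_{s+t}(x,\cdot)=\int\bar P_s(x,dy)\,\bar P_t(y,\cdot)
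  \qquad\forall t\ge0 .
  \end{equation}
\end{defi}
The exceptional set of times may depend on $x$, as in the almost sure
Markov property of \cite{FR}. For Wiener noise, degenerate or not,
Markov solutions exist by \cite{Ro10}, which builds on \cite{FR}. The
energy inequality is written there with the solution of the Stokes
equation in place of $QZ$. This is equivalent, because the two differ
by a $C^1$ curve in $Q\R^d$. For Markov selections with jumps see
\cite{DZ}; we do not discuss their existence here.

\begin{thm}\label{thm:Markov}
  Assume \emph{(H1)} and \emph{(H2)}, and let $\bar P$ be any Markov
  solution.
  \begin{itemize}
  \item[\emph{(i)}] For all $t>0$ and $x\in H$, the measure
    $\bar P_t(x,\cdot)$ is equivalent to $\mm$. The identity
    \eqref{eq:CK} holds without exceptional times.
  \item[\emph{(ii)}] For all $t>0$, the map $x\mapsto\bar P_t(x,\cdot)$
    is continuous on $V$ in total variation.
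  \item[\emph{(iii)}] There is at most one invariant probability
    measure.
  \item[\emph{(iv)}] If $\E|Z_1|^p<\infty$ for some $p\in\,]0,1]$,
    then an invariant probability measure $\mu$ exists, and
    \[
    \|\bar P_t(x,\cdot)-\mu\|_{\TV}\le C(1+|x|^p)\,e^{-ct}
    \qquad\forall x\in H,\ t\ge0 .
    \]
  \end{itemize}
\end{thm}
\begin{proof}
  (i) By Theorem~\ref{thm:Leray}, $\mm\ll\bar P_t(x,\cdot)$. Let
  $\mm(\Gamma)=0$. By the same theorem and Fubini's theorem, for
  almost every $r$ the function $\bar P_r1_\Gamma$ vanishes
  $\mm$-almost everywhere. Choose such an $r\in\,]0,t[$ for which, in
  addition, $\bar P_{t-r}(x,\cdot)\ll\mm$ and \eqref{eq:CK} holds at
  time $t-r$. Then
  $\bar P_t(x,\Gamma)=\bar P_{t-r}\bar P_r1_\Gamma(x)=0$.

  Next fix $s,t>0$ and a bounded Borel function $\varphi$. For almost
  every $r$ we have $\bar P_r\bar P_t\varphi=\bar P_{r+t}\varphi$
  $\mm$-almost everywhere. Choose such an $r\in\,]0,s[$ for which
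  \eqref{eq:CK} holds for $x$ at time $s-r$. Since
  $\bar P_{s-r}(x,\cdot)\ll\mm$,
  \[
  \bar P_s\bar P_t\varphi(x)=\bar P_{s-r}\bar P_r\bar P_t\varphi(x)
  =\bar P_{s-r}\bar P_{r+t}\varphi(x)=\bar P_{s+t}\varphi(x).
  \]

  (ii) By \eqref{eq:ws}, $\bar P_s(x,\cdot)\ge P_s(x,\cdot)$ for
  $x\in V$. For $x$ in a bounded subset of $V$ and small $s$, the
  difference has mass at most $Cs$, by Lemma~\ref{lm:local} and
  \eqref{eq:tails}. Hence, for small $s\le t$,
  \[
  \|\bar P_t(x,\cdot)-\bar P_t(y,\cdot)\|_{\TV}\le
  \|P_s(x,\cdot)-P_s(y,\cdot)\|_{\TV}+Cs .
  \]
  Let $y\to x$, using Theorem~\ref{thm:SF}, and then let $s\to0$.

  (iii) If $\mu_1\ne\mu_2$ were invariant, the measures
  $(\mu_1-\mu_2)^\pm$ would be nonzero, invariant and mutually
  singular. This is impossible, since by (i) every nonzero finite
  invariant measure is equivalent to $\mm$.

  (iv) We use Harris' theorem in the following form
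  \cite[Thm.~1.5]{HMS}. Suppose that a Markov semigroup admits a
  function $U\ge0$ with $\bar P_tU\le Ce^{-ct}U+C$. Suppose also that
  for each sublevel set of $U$ there are $t,\varepsilon>0$ such that
  $\|\bar P_t(x,\cdot)-\bar P_t(y,\cdot)\|_{\TV}\le2-\varepsilon$ for
  all $x,y$ in that set. Then there is an invariant probability
  measure $\mu$, and
  $\|\bar P_t(x,\cdot)-\mu\|_{\TV}\le C(1+U(x))e^{-ct}$. By
  Lemma~\ref{lm:lyap}, the first condition holds for $U(x)=g(|x|^2)$.

  To check the second, let $|x|\le R$. By Lemma~\ref{lm:lyap}, there
  are $R'$, depending only on $R$, and $r\in\,]0,1]$ such that
  $\bar P_r(x,\{\|y\|\le R'\})\ge1/2$. By Lemma~\ref{lm:local}, there
  are $\delta\le1/2$ and a compact set
  $\mathcal{C}=\{y:\|e^{\sqrt\delta|\nabla|}y\|\le C\}$ in $V$, both
  depending only on $R'$, such that
  $\bar P_{r+\delta}(x,\mathcal{C})\ge1/4$. By Theorem~\ref{thm:SF},
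  there is an open ball $O$ about the origin of $V$ on which
  $\|P_1(y,\cdot)-\mm\|_{\TV}\le\mm(V)/4$. The function
  $(t,y)\mapsto P_t(y,O)$ is positive by Corollary~\ref{cor:eq}. It is
  lower semicontinuous by Lemma~\ref{lm:stab}(i) and Fatou's lemma.
  Hence it is bounded below on $[1/2,2]\times\mathcal{C}$, and
  $\bar P_2(x,O)\ge c_R>0$. It follows that
  $\bar P_3(x,\cdot)\ge c_R\,\mm_x$, where $\mm_x$ is an average of
  the measures $P_1(y,\cdot)$, $y\in O$. In particular
  $\|\mm_x-\mm\|_{\TV}\le\mm(V)/4$. For $|x|,|x'|\le R$, the measure
  $\mm_x\wedge\mm_{x'}$ therefore has mass at least $\mm(V)/2$. Thus
  \[
  \|\bar P_3(x,\cdot)-\bar P_3(x',\cdot)\|_{\TV}\le2-c_R\,\mm(V).
  \qedhere
  \]
\end{proof}

\section{Failure of smoothing: subordinators with few small jumps}
\label{sec:fail}
We now drop (H1) and (H2). If the noise has few small jumps, the
solution depends, up to a tiny error, on fewer parameters than the
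number of modes of the initial datum that it remembers. The next proof
turns this observation into a counting argument. Entropy was used in a
related way in \cite{Sh08}, to disprove exact controllability of the
Euler equations.

\begin{thm}\label{thm:fail}
  Assume that $\xi=0$ and
  $\liminf_{\lambda\to\infty}\Phi(\lambda)/(\log\lambda)^{3/2}=0$. For
  every $t>0$ and $x_0\in V$ there is a Borel set $\Gamma$ that
  carries $P_t(x_0,\cdot)$ and satisfies $P_t(x,\Gamma)=0$ for a dense
  set of $x\in V$. In particular, $P_t$ is not strong Feller for any
  $t>0$, whatever the finite set $\K$.
\end{thm}
\begin{proof}
  Choose $\lambda_j\to\infty$ and integers $n_j,N_j\to\infty$ such that
  \[
  \Phi(\lambda_j)=o(n_j),\qquad n_j=o(N_j^3),\qquad N_j^2=o(\log\lambda_j).
  \]
  The subordinator has no drift, and
  $\int(1\wedge\lambda s)\,m(ds)\le2\Phi(\lambda)$. On $[0,t]$, the
  mean number of its jumps larger than $1/\lambda_j$ is thus at most
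  $2t\Phi(\lambda_j)$. The other jumps contribute to $Z$ a martingale
  whose second moment is at most $C\Phi(\lambda_j)/\lambda_j$. Let
  $\mathcal{S}_j$ be the set of paths that are uniformly within
  $\lambda_j^{-1/3}$ of a step function with at most $n_j$ jumps on
  $[0,t]$. Then $Z\in\mathcal{S}_j$ with probability tending to one.
  Passing to a subsequence, we may assume that almost surely
  $Z\in\mathcal{S}_j$ for all large $j$, and that $\sum_j1/N_j\le1$.

  Fix $R\in\N$. Round the jump times and the values of the step
  functions to grids of mesh $1/\lambda_j$. This divides the paths in
  $\mathcal{S}_j$ that are bounded by $R$ into at most
  $\lambda_j^{Cn_j}$ classes. Each class has diameter at most
  $C\lambda_j^{-1/3}$ for the distance that appears in
  Lemma~\ref{lm:stab}(ii). By that lemma, the points
  $\Psi_t(x_0,\omega)$, with $\omega\in\mathcal{S}_j$ and
  $(x_0,\omega)$ $R$-bounded, lie in a union $\Gamma_{R,j}$ of at most
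  $\lambda_j^{Cn_j}$ balls of $H$ of radius $C\lambda_j^{-1/3}$. The
  set
  \[
  \Gamma=V\cap\bigcup_R\,\liminf_j\Gamma_{R,j}
  \]
  therefore carries $P_t(x_0,\cdot)$.

  Let $x_1\in V$ and $\varepsilon>0$. Let $h_j$ be uniformly
  distributed in $\{h\in V_{N_j}:|h|\le N_j^{-2}\}$, independently of
  each other and of $Z$. The random point
  $x=x_1+\varepsilon\sum_jh_j$ satisfies $\|x-x_1\|\le\varepsilon$.
  Fix $R,R'\in\N$, and condition on $Z$ and on all $h_i$ with $i\ne j$.
  Consider the values of $h_j$ for which $(x,Z)$ is $R'$-bounded and
  $\Psi_t(x,Z)$ lies in a given ball of $\Gamma_{R,j}$. By
  Lemma~\ref{lm:stab}(iii), they form a set whose diameter in $H$ is
  at most
  \[
  C\varepsilon^{-1}e^{CN_j^2}\lambda_j^{-1/3}\le N_j^{-2}\lambda_j^{-1/4}
  \]
  for large $j$. Since $\dim V_{N_j}\ge cN_j^3$, we obtain
  \[
  \P\bigl((x,Z)\text{ is $R'$-bounded},\ \Psi_t(x,Z)\in\Gamma_{R,j}\bigr)
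  \le\lambda_j^{Cn_j-cN_j^3}\longrightarrow0 .
  \]
  By Fatou's lemma and a union over $R$ and $R'$, we get
  $P_t(x,\Gamma)=0$ almost surely. This proves the density statement.

  Finally, $Z$ is uniformly small on $[0,t]$ with positive
  probability, so $P_t1(0)>0$ by Lemma~\ref{lm:stab}(i). For $x_0=0$,
  the function $P_t1_\Gamma$ is thus discontinuous at the origin.
\end{proof}

\begin{ex}[Variance-gamma noise]
  For a gamma subordinator one has
  $\Phi(\lambda)=a\log(1+\lambda/a')$ with $a,a'>0$. In $\R^d$, the
  semigroup of $W\circ T$ is then strong Feller at all positive times,
  and it maps bounded functions to $C^k_b$ for $t>k/(2a)$, see
  \cite{KM}. By Theorem~\ref{thm:fail}, the semigroup $P_t$ associated
  to \eqref{eq:ns} with the same noise is not strong Feller at any
  time, even when (H1), and hence the bracket condition, holds.
\end{ex}

\end{document}
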